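# Short circuits in minor-closed classes of matroids

Claude

*Autonomous unpublished manuscript*

**Abstract.** Geelen, Gerards and Whittle conjectured that girth can be computed in polynomial time in every proper minor-closed class of binary matroids. We prove this with a zero-error randomized algorithm, and we give a deterministic algorithm running in time $n^{O(\log\log n)}$. We determine exactly which minor-closed classes of matroids have polynomially many near-minimum circuits, and show that the same classes satisfy a Moore bound. We deduce the logarithmic girth conjecture of Geelen, Gerards and Whittle, and an Erdős–Pósa theorem for matroid circuits with the optimal bound $O(k\log k)$. We use neither Seymour's decomposition theorem nor the matroid minors structure theorem. The key fact is that near-minimum circuits have bounded VC-dimension.

## 1. Introduction

Drummond, Fife, Grace and Oxley [5] determined the regular matroids in which the symmetric difference of two distinct intersecting circuits is always a circuit. They use Seymour's decomposition theorem, and they show that their characterization fails for binary matroids.

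The most basic questions about circuits follow the same pattern. How short is a shortest circuit? How many short circuits are there? Can one be found efficiently? These questions have good answers for regular matroids, through Seymour's theorem, and bad answers for general binary matroids. We show that the good answers hold far more widely.

Throughout, $M$ is a matroid on a set $E$ of $n$ elements with positive weights $w$, which equal 1 if none are specified. The *girth* $g$ is the least weight of a circuit. A circuit is *$\alpha$-minimum* if its weight is at most $\alpha g$. The *nullity* of $X\subseteq E$ is $\nu(X)=|X|-r(X)$, and $\nu=\nu(M)=\nu(E)$. Logarithms are to base 2.

**Definition.** A minor-closed class of matroids is *tame* if it omits some uniform matroid and, for each prime $p$, omits some $\mathrm{GF}(p)$-representable matroid.

The following classes are tame:

- every proper minor-closed class of binary matroids;
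- every minor-closed class of $\mathrm{GF}(p^k)$-representable matroids that omits some $\mathrm{GF}(p)$-representable matroid;
- the real- or complex-representable matroids that exclude a fixed uniform minor.

### Computing the girth

Computing girth is NP-hard for binary matroids [27], and takes polynomial time for regular matroids. Geelen, Gerards and Whittle conjectured that it takes polynomial time in the first two kinds of class above [11, Conjectures 5.1 and 5.2].

Geelen and Kapadia [13] gave randomized algorithms for bounded-rank perturbations of graphic matroids and for their duals. The dual case has been derandomized [3]. Chandrasekaran, Chekuri and Zhu [2] showed that random deletion finds shortest circuits in regular matroids, and remarked that this extends to their bounded-rank perturbations. They asked whether it works in every proper minor-closed class of binary matroids.

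**Theorem 1.** *Fix a tame class $\mathcal M$ and $\alpha\ge1$. Given $M\in\mathcal M$ by an independence oracle, with positive rational weights, one can compute the girth and list all $\alpha$-minimum circuits*

*(a) by a randomized algorithm that is always correct and runs in expected polynomial time;*

*(b) by a deterministic algorithm using $n^{O(\log\log n)}$ oracle calls and arithmetic operations.*

Part (a) proves both conjectures with zero-error randomization. We do not obtain a deterministic polynomial-time algorithm.

### Counting short circuits

Cographic and graphic matroids have $n^{O(\alpha)}$ $\alpha$-minimum circuits, by theorems of Karger [21] and Subramanian [25]. Subramanian asked which other matroids have polynomially many. For regular matroids, Gurjar and Vishnoi [17], following [16], proved the bound $n^{O(\alpha^2)}$. This was recently improved to $n^{O(\alpha)}$ in [2] and to $(O(n))^{2\alpha}$ by Streit [24]. Gurjar and Vishnoi asked about proper minor-closed classes over finite fields.

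**Theorem 2.** *For each tame class $\mathcal M$ there is a constant $c$ such that, for every $\alpha\geq 1$, every weighted $M\in\mathcal M$ with $n\ge2$ has at most $n^{c\alpha\log(2\alpha)}$ $\alpha$-minimum circuits. If the members of $\mathcal M$ are representable over a fixed finite field, the bound improves to $n^{c\alpha}$.*

### A Moore bound

The next inequality was known for graphs, where it is tight up to the constant (see [1]), and for regular matroids (see [2]).

**Theorem 3.** *For each tame class $\mathcal M$ there is a constant $c$ such that every weighted $M\in\mathcal M$ of nullity $\nu\ge1$ satisfies*
$$g\le c\,\frac{\log(2\nu)}{\nu}\,w(E).$$

In particular, a linear code of dimension $k$ whose matroid lies in a tame class has relative distance $O(\log(2k)/k)$. Conjectures 6.1 and 6.2 of [11] say that such codes are not asymptotically good. Nelson and van Zwam [23] derived this from the structure theory announced in [11]. Theorem 3 gives an independent proof with the optimal rate of decay.

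Tameness is exactly the right hypothesis.

**Proposition 4.** *If a minor-closed class is not tame, then the conclusions of Theorems 2 and 3 both fail for it, even with unit weights and $\alpha=1$.*

### Logarithmic girth and disjoint circuits

**Theorem 5.** *For all positive integers $\ell,t$ there is a constant $c$ with the following properties. Let $M$ be a matroid with no $U_{\ell,\ell+2}$-minor and no $M^*(K_t)$-minor.*

*(a) If $M$ is nonempty and cosimple, it has a circuit of size at most $c\log\bigl(2+\min\{r(M),\nu(M)\}\bigr)$.*

*(b) For every $k\geq1$, either $M$ has $k$ disjoint circuits, or some set of at most $ck\log(2k)$ elements meets every circuit.*

Part (a) proves Conjecture 5.5 of [11], which is the case of matroids over a fixed finite field. Geelen [9] had proved the bound $o(\nu)$. Davies, Hatzel, Knauer, McCarty and Ueckerdt [4] proved a constant bound over finite fields when $M(K_t)$ is also excluded.

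In part (b), the existence of some bound depending on $k$ is due to Geelen, Gerards and Whittle [10], and was extended to larger classes by Geelen and Kabell [12]. The order $k\log k$ is best possible already for graphs [7].

In Section 7 we return to the matroids of [5] and describe them in the binary case.

### Method

A member of a tame class has polynomial density, and so does its dual. We use the first fact to show that a union of a few short circuits has small nullity. We use the second to show that such a union cannot have a complicated Venn diagram. This bounds the VC-dimension of the short circuits. We then destroy circuits in rounds, doubling the girth in each round.

Several ingredients have precedents. Growth rates were interpreted as shatter functions in [4], for the fundamental circuits of one basis. Doubling the girth in rounds appears in work on the isolation lemma [8, 16]. Counting circuits by their survival probability comes from [21, 2]. The base-packing step in Theorem 1(b) follows [22, 3].

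## 2. Tools

Fix a tame class $\mathcal M$. Constants depend only on $\mathcal M$ unless stated otherwise. The girth of a set $X$ means that of $M|X$, and is infinite if $X$ is independent.

The nullity $\nu(X)$ is the least number of elements whose removal makes $X$ independent. Each circuit $C\subseteq X$ is the only circuit in $X\setminus Z$ for some $Z$ of size $\nu(X)-1$. To see this, take $e\in C$ and extend $C-e$ to a basis of $X$. So, for $n\ge 2$:

> **(N)** A set of nullity at most $j$ contains at most $n^j$ circuits, and they can be listed in time $n^{j+O(1)}$. If $M$ is $\mathrm{GF}(q)$-representable, there are at most $q^j$ of them.

The last bound holds because circuits are supports of vectors in a null space of dimension at most $j$.

**Density.** Geelen and Nelson [15, Theorem 1.1] proved the following. Let $a\ge1$, and suppose that a minor-closed class contains neither all rank-$(a+1)$ uniform matroids nor, for any $q$, all $\mathrm{GF}(q)$-representable matroids. Then there is a $d$ such that every member $N$ can be covered by at most $(r(N)+1)^d$ sets of rank at most $a$.

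**Lemma 2.1.** *There are positive integers $a,d$ with the following property. If $N$ or $N^*$ lies in $\mathcal M$, and $X\subseteq E(N)$ has no dependent subset of size $a+1$, then $|X|\le a(r(N)+1)^d$.*

*Proof.* The class $\mathcal M$ omits the self-dual matroid $U_{a+1,2a+2}$ for some $a\geq1$. Representability is preserved by duality and by field extension. So the theorem of Geelen and Nelson applies both to $\mathcal M$ and to its dual class. A set of rank at most $a$ contains at most $a$ elements of $X$. ∎

**VC-dimension.** A family $\mathcal F$ *shatters* $X$ if every subset of $X$ equals $F\cap X$ for some $F\in\mathcal F$. Its *VC-dimension* is the largest size of a shattered set. We use two standard facts about a family $\mathcal F$ of VC-dimension at most $D$ on a finite weighted set $Y\neq\emptyset$.

- *The Sauer–Shelah lemma:* $|\mathcal F|\le(|Y|+1)^D$.
- *The $\varepsilon$-net theorem* [18]: for $L\ge1$, some set of $O_D(L\log(2L))$ elements meets every member of $\mathcal F$ of weight at least $w(Y)/L$.

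For binary classes, Lemma 2.1 follows directly from the Sauer–Shelah lemma, with $a=1$. View the columns of a standard representation as subsets of a basis $B$. If they shatter a $t$-set $T$, then contracting $B\setminus T$ gives a $\mathrm{PG}(t-1,2)$-minor.

**Base packing.** By Edmonds' theorem [6], a matroid $N$ has $m$ disjoint bases if and only if $|Y|\ge m\bigl(r(N)-r(E(N)\setminus Y)\bigr)$ for all $Y\subseteq E(N)$. One can decide this, and find the bases, in polynomial time.

## 3. Short circuits have bounded VC-dimension

**Lemma 3.1.** *If $M\in\mathcal M$ has girth at least $\gamma>0$ and $w(E)\le L\gamma$, where $L\ge1$, then $\nu(M)=O(L^{2d})$.*

*Proof.* Let $s=\nu(M)$. We may assume $s\ge2$. Let $B$ be a basis, and put
$$m_0=\bigl\lceil L\ln\bigl(2(a+1)s^{a+1}\bigr)\bigr\rceil,\qquad m=(a+1)m_0.$$
Draw $m$ elements independently, choosing $e$ with probability $w(e)/w(E)$. Let $R$ be the set of elements drawn.

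Fix $A\subseteq E\setminus B$ with $|A|=a+1$, so that $\nu(B\cup A)=a+1$. Split the draws into $a+1$ blocks of $m_0$, and remove the drawn elements from $B\cup A$ block by block. Suppose the current set contains a circuit at the start of a block. The block misses that circuit with probability at most $e^{-m_0/L}$, and otherwise the nullity falls. Hence
$$\Pr\bigl[(B\cup A)\setminus R\text{ is dependent}\bigr]\le(a+1)e^{-m_0/L}\le\tfrac12s^{-(a+1)}.$$
There are at most $s^{a+1}$ choices of $A$. So we can fix $R$ such that all the sets $(B\cup A)\setminus R$ are independent.

The minor $M/(B\setminus R)$ has rank at most $m$. In it, the set $E\setminus(B\cup R)$ has at least $s-m$ elements and no dependent subset of size $a+1$. Lemma 2.1 gives
$$s\le m+a(m+1)^d=O\bigl((L\log s)^d\bigr).$$
Since $(\log s)^d=O(\sqrt s)$, we get $s=O(L^{2d})$. ∎

**Lemma 3.2.** *There is a constant $D$ such that, if $M\in\mathcal M$ has girth at least $\gamma>0$, then its circuits of weight at most $2\gamma$ form a family of VC-dimension at most $D$.*

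*Proof.* Suppose these circuits shatter a set $X$ of size $x\ge a+1$. There are $t=O(\log x)$ subsets $X_1,\dots,X_t$ of $X$ with the following property:

> for every $A\subseteq X$ of size $a+1$ and every $e\in A$, some $i$ has $X_i\cap A=\{e\}$.

Indeed, $t$ independent uniformly random subsets fail with probability at most $x^{a+2}(1-2^{-a-1})^t$.

Choose circuits $C_i$ of weight at most $2\gamma$ with $C_i\cap X=X_i$, and let $U=C_1\cup\dots\cup C_t$. Then $X\subseteq U$ and $w(U)\le2t\gamma$. Lemma 3.1, applied to $M|U$, gives $\nu(U)=O(t^{2d})$.

A circuit and a cocircuit never meet in exactly one element. So no $(a+1)$-subset of $X$ contains a cocircuit of $M|U$. We may therefore apply Lemma 2.1 to $X$ in $(M|U)^*$, which has rank $\nu(U)$. This gives
$$x\le a(\nu(U)+1)^d=O\bigl((\log x)^{2d^2}\bigr).$$
Hence $x$ is bounded. ∎

The Sauer–Shelah lemma and the $\varepsilon$-net theorem now give the following. For (ii), apply the latter to the sets $C\cap Y$.

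**Corollary 3.3.** *There are constants $b,c_1\ge1$ with the following property. Let $M\in\mathcal M$ have at most $n$ elements, where $n\geq2$, and girth at least $\gamma>0$. Let $\mathcal F$ be its family of circuits of weight at most $2\gamma$. Then:*

*(i) $|\mathcal F|\le n^b$;*

*(ii) for every nonempty $Y\subseteq E$ and every $L\ge1$, some set of at most $c_1L\log(2L)$ elements meets every $C\in\mathcal F$ with $w(C\cap Y)\ge w(Y)/L$.*

## 4. The Moore bound, random deletion and counting

**Proof of Theorem 3.** Let $L=w(E)/g\ge1$. We construct sets $E=X_0\supseteq X_1\supseteq\cdots$ such that $X_i$ has girth at least $2^ig$.

Suppose $X_i$ is dependent. Then $L_i=L/2^i$ is at least 1, and every circuit in $X_i$ has weight at least $w(X_i)/L_i$. By Corollary 3.3(ii), applied to $M|X_i$, removing at most $c_1L_i\log(2L_i)$ elements destroys all circuits of weight at most $2^{i+1}g$. Let $X_{i+1}$ be what remains.

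The process ends with an independent set. Therefore
$$\nu\le\sum_i c_1L_i\log(2L_i)\le2c_1L\log(2L).$$
If $L\le\nu$, this gives $\nu\le2c_1L\log(2\nu)$. If $L>\nu$, that inequality is trivial. ∎

The next theorem is a random version of the same argument. Together with the proof of Theorem 2, it answers the question of [2].

**Theorem 4.1.** *There are constants $\beta,c_2$ with the following property. Let $M\in\mathcal M$ have at most $n$ elements, where $n\ge2$, and girth at least $\gamma>0$. Let $S$ contain each element $e$ independently, with probability at most $n^{-\beta w(e)/\gamma}$. Then, for every integer $k\ge1$,*
$$\Pr\bigl[\nu(S)>c_2k\log k\bigr]\le n^{-k}.$$
*In particular, $S$ is independent with probability at least $1-1/n$.*

*Proof.* Let $\beta=4(b+2)$ and $c_2=16c_1$. Replacing each $w(e)$ by $\min\{w(e),\gamma\}$ preserves the hypotheses, so we may assume $w(E)\le n\gamma$.

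Let $h=\lfloor\log n\rfloor+1\le n$ and $\gamma_i=2^i\gamma$. Take independent random sets $S_0,\dots,S_{h-1}$, where $S_i$ contains each $e$ independently with probability $n^{-\beta w(e)/(2\gamma_i)}$. Their intersection contains $e$ with probability at least $n^{-\beta w(e)/\gamma}$. So we may couple the sets in such a way that $S\subseteq\bigcap_iS_i$.

We define sets $X_i$ of girth at least $\gamma_i$, where $X_i$ depends only on $S_0,\dots,S_{i-1}$. Start with $X_0=E$. Given $X_i$, call a circuit in $X_i$ *short* if its weight is at most $2\gamma_i$. Call a sequence of short circuits *spread* if each has weight at least $\gamma_i/2$ outside the union of its predecessors. Let $J_i$ be the greatest length of a spread sequence whose circuits all lie in $S_i$.

There are at most $n^{bj}$ spread sequences of length $j$, and the union of each has weight at least $j\gamma_i/2$. Hence
$$\Pr[J_i\ge j\mid S_0,\dots,S_{i-1}]\le n^{bj}n^{-\beta j/4}=n^{-2j}.\tag{1}$$

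If $J_i=0$, then no short circuit lies in $S_i$, and we put $Z_i=\emptyset$. Otherwise let $Y$ be the union of a longest spread sequence in $S_i$, so that $w(Y)\le2J_i\gamma_i$. Every short circuit $C\subseteq S_i$ has $w(C\setminus Y)<\gamma_i/2$, and so
$$w(C\cap Y)>\gamma_i/2\ge w(Y)/(4J_i).$$
By Corollary 3.3(ii), some set $Z_i$ of at most $4c_1J_i\log(8J_i)$ elements meets all these circuits. In either case,
$$X_{i+1}=(X_i\cap S_i)\setminus Z_i$$
has girth at least $\gamma_{i+1}$.

Since $\gamma_h>w(E)$, the set $X_h$ is independent. It contains $S\setminus\bigcup_iZ_i$, so $\nu(S)\le\sum_i|Z_i|$.

Let $J=\sum_iJ_i$, and suppose first that $J<k$. If $k=1$, then $\nu(S)=0$. If $k\ge2$, then $\nu(S)\le4c_1k\log(8k)\le c_2k\log k$.

If instead $J\ge k$, there are integers $0\le j_i\le J_i$ with sum $k$. There are at most $h^k\le n^k$ vectors $(j_0,\dots,j_{h-1})$ of nonnegative integers with sum $k$. For each one, (1) shows that $J_i\ge j_i$ holds for all $i$ with probability at most $n^{-2k}$. Hence $\Pr[J\ge k]\le n^{-k}$. ∎

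**Proof of Theorem 2.** We may assume that $M$ has a circuit. We may also assume $\alpha\le n$, since otherwise $2^n\le n^\alpha$.

Let $S$ contain each $e$ independently with probability $n^{-\beta w(e)/g}$. Put $k=\lceil\beta\alpha\rceil+1$ and $j=\lfloor c_2k\log k\rfloor$. By Theorem 4.1, every $\alpha$-minimum circuit $C$ satisfies
$$\Pr[C\subseteq S\text{ and }\nu(S)\le j]\ge n^{-\beta\alpha}-n^{-k}\ge\tfrac12n^{-\beta\alpha}.$$
By (N), at most $n^j$ of these events occur at once. So there are at most $2n^{\beta\alpha+j}$ such circuits, and $j=O(\alpha\log(2\alpha))$.

Over $\mathrm{GF}(q)$ the bound is $2n^{\beta\alpha}q^j$. This is $n^{O(\alpha)}$, because $j=O(\alpha\log n)$. ∎

**Proof of Proposition 4.** The class contains all uniform matroids, or all $\mathrm{GF}(p)$-representable matroids for some prime $p$.

In the first case, take $U_{s,2s}$. It has girth $s+1$, nullity $s$, and $\binom{2s}{s+1}$ shortest circuits.

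In the second case, take the matroid of a parity-check matrix of the generalized Reed–Muller code of polynomials of degree at most $s(p-1)$ on $\mathrm{GF}(p)^{2s}$. This code has length $n=p^{2s}$, dimension at least $n/2$, and minimum distance $p^s$ [20]. It contains the indicator function of every $s$-dimensional subspace, since that function is a product of $s$ factors $1-f^{p-1}$ with $f$ linear. Thus $\nu\ge n/2$ and $g=\sqrt n$, and there are at least $p^{s^2}=n^{s/2}$ shortest circuits.

In both cases, both conclusions fail as $s\to\infty$. ∎

## 5. The algorithms

In this section constants may also depend on $\alpha$. We assume that $M$ has a circuit and that $n$ exceeds a suitable constant, since smaller instances can be solved by brute force.

### Normalization

Let $\gamma_0$ be least such that $\{e:w(e)\le\gamma_0\}$ is dependent. Then $\gamma_0\le g\le n\gamma_0$.

It suffices to have a procedure that, given $0<\gamma\le g$, lists the circuits of weight at most $A\gamma$, where $A=\lceil2\alpha\rceil$. Start with $\gamma=\gamma_0$, and double $\gamma$ as long as the list has no circuit of weight at most $2\gamma$. After $O(\log n)$ calls we have $\gamma\le g\le2\gamma$, and the list contains every $\alpha$-minimum circuit.

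Given $\gamma$, delete the elements of weight greater than $A\gamma$, and replace each remaining weight by $\lceil nw(e)/\gamma\rceil$. It now suffices to solve the following problem and filter its output.

> The matroid has at most $n$ elements, positive integer weights $w(e)\le An$, and girth at least $n$. List its circuits of weight at most $W=(A+1)n$.

Give each element $e$ its own $w(e)$ *tokens*.

### Proof of Theorem 1(a)

Let $t=\lceil4\beta(A+1)\ln n\rceil$ and $m=\lceil W/t\rceil$. For large $n$ we have $m\le2W/t$. Form $m$ groups of $2t$ buckets each, and put every token independently into a uniformly random bucket.

For each set $T$ of $t$ buckets from a single group, let $S_T$ be the set of elements with no token in $T$. The number of sets $T$ is $Q\le m4^t=n^{O(1)}$.

*Whatever the random choices, every set $K$ of weight at most $W$ lies in some $S_T$.* Indeed, some group receives at most $W/m\le t$ tokens of $K$. At least $t$ of its buckets therefore contain no token of $K$.

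For fixed $T$, the elements lie in $S_T$ independently, and
$$\Pr[e\in S_T]=\Bigl(1-\frac1{2m}\Bigr)^{w(e)}\le\exp\Bigl(-\frac{t\,w(e)}{4W}\Bigr)\le n^{-\beta w(e)/n}.$$
Choose a constant integer $k$ with $n^k\ge2Q$. By Theorem 4.1 with $\gamma=n$, with probability at least $1/2$ every $S_T$ has nullity at most $c_2k\log k$.

The algorithm tests this condition, and repeats the random assignment until it holds. It then lists the circuits in each $S_T$, using (N). The expected time is polynomial, and no circuit of weight at most $W$ is ever missed. ∎

### Proof of Theorem 1(b)

**Lemma 5.1.** *In polynomial time one can construct a family $\mathcal S$ of subsets of $E$ with the following property. Let $w(K)\le W$, and let $\mathcal C$ be a family of at most $n^b$ sets, each satisfying $w(C\setminus K)\ge n/2$. Then some $S\in\mathcal S$ contains $K$ and contains no member of $\mathcal C$.*

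*Proof.* Choose a prime $p=n^{O(1)}$ that exceeds both $8W$ and the number of tokens. Identify the tokens with distinct elements of $\mathbb Z_p$. A pair $v=(x,y)\in\mathbb Z_p^2$ *marks* the token $z$ if
$$xz+y\in\{0,\dots,\lfloor p/(4W)\rfloor-1\}.$$
Let $H_v$ be the set of elements with a marked token. For uniformly random $v$, the tokens are marked pairwise independently, each with the same probability $\theta\in[1/(8W),\,1/(4W)]$.

Say that $v$ *separates* $C\in\mathcal C$ if $H_v$ meets $C$ and misses $K$. Select $\lceil n/2\rceil$ tokens of $C\setminus K$. Together with the tokens of $K$, they number at most $2W$. Each selected token is the only marked one among these with probability at least $\theta(1-2W\theta)\ge\theta/2$. These events are disjoint. So $v$ separates $C$ with probability at least
$$n\theta/4\ge\delta:=\frac1{32(A+1)}.$$

Take the explicit 8-regular Margulis–Gabber–Galil expander on $\mathbb Z_p^2$ (see [19]). A random walk with $t$ vertices, started at a uniformly random vertex, avoids a given set of density at least $\delta$ with probability $e^{-\Omega_\delta(t)}$ [26, Theorem 4.17]. Take $t=O(\log n)$ large enough that this is less than $n^{-b}$. Then some walk $v_1,\dots,v_t$ contains a separating vertex for every $C\in\mathcal C$.

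Let $\mathcal S$ consist of the sets $E\setminus\bigcup_{i\in I}H_{v_i}$, over all walks $v_1,\dots,v_t$ and all $I\subseteq\{1,\dots,t\}$. There are at most $p^2 16^t=n^{O(1)}$ of them. The walk just found, with $I=\{i:H_{v_i}\cap K=\emptyset\}$, gives the required set. ∎

Let $h=\lceil\log\log(2n)\rceil$, and let $K$ be a circuit of weight at most $W$.

**Claim.** *There are sets $S_0,\dots,S_{h-1}\in\mathcal S$ containing $K$, and a set $Z$ of size $O(1)$, such that $X=(\bigcap_iS_i)\setminus Z$ has girth at least $2^hn$.*

Start with $X_0=E$, and suppose $X_i$ has girth at least $2^in$. It contains at most $n^b$ circuits of weight at most $2^{i+1}n$. By Lemma 5.1, choose $S_i\supseteq K$ that contains none of those with $w(C\setminus K)\ge n/2$.

Each of the others has $w(C\cap K)>n/2$. By Corollary 3.3(ii), with $Y=K\cap X_i$ and $L=2(A+1)$, they are all met by a set $Z_i$ of size $O(1)$. They also have weight less than $(A+2)n$. So there are none once $2^i\ge A+2$, and we then take $Z_i=\emptyset$. Setting $X_{i+1}=(X_i\cap S_i)\setminus Z_i$ and $Z=\bigcup_iZ_i$ proves the claim.

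Since $2^h\ge\log(2n)$, Theorem 3 gives $\nu(Y)\le c\,w(Y)/n$ for every $Y\subseteq X$. Put $m=\lfloor n/c\rfloor$ and $N=(M|X)^*$. Then
$$m\bigl(r(N)-r_N(X\setminus Y)\bigr)=m\,\nu(Y)\le w(Y)\qquad(Y\subseteq X).$$
Apply Edmonds' theorem after replacing each element $e$ of $N$ by $w(e)$ parallel copies. It gives $m$ bases of $N$ that together use each $e$ at most $w(e)$ times.

In any such packing, some basis $B^*$ has $|B^*\cap K|\le W/m=O(1)$. The set $B=X\setminus B^*$ is independent in $M$, and $|K\setminus B|\le|Z|+W/m=O(1)$.

The algorithm tries all $n^{O(h)}$ choices of $(S_0,\dots,S_{h-1},Z)$, and computes a packing whenever one exists. For each resulting $B$ and each set $F$ of the required bounded size, it lists the circuits in $B\cup F$, using (N). This finds every circuit of weight at most $W$ in time $n^{O(\log\log n)}$. ∎

## 6. Logarithmic girth and the Erdős–Pósa bound

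**Proof of Theorem 5.** The class in question is tame, because $M^*(K_t)$ is representable over every field. By the linear case of the Growth Rate Theorem [14], due to Geelen and Whittle, there is a $\lambda$ such that every simple matroid $N$ with no $U_{2,\ell+2}$-minor and no $M(K_t)$-minor has at most $\lambda r(N)$ elements.

(a) Applying this to $M^*$ gives $n\le\lambda\nu$. Theorem 3 then gives
$$g\le c'\log(2\nu)\tag{2}$$
for a constant $c'$. If $g>a+1$, Lemma 2.1 also gives $\nu\le n\le a(r(M)+1)^d$. Hence $g=O(\log(r(M)+2))$ as well.

(b) Suppose $\nu\ge1$. The cosimplification of $M$ has nullity $\nu$. So, by (2), some circuit $C$ of $M$ is a union of at most $c'\log(2\nu)$ series classes. Deleting $C$ lowers the nullity by $r_{M^*}(C)\le c'\log(2\nu)$.

Repeating this gives at least $\nu/(c'\log(2\nu))$ disjoint circuits. If $M$ does not have $k$ disjoint circuits, then $\nu<c'k\log(2\nu)$, and so $\nu=O(k\log(2k))$. The complement of a basis has $\nu$ elements and meets every circuit. ∎

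## 7. Binary circuit-difference matroids

A matroid is *circuit-difference* if $C_1\triangle C_2$ is a circuit whenever $C_1$ and $C_2$ are distinct intersecting circuits. By [5], with finitely many exceptions, the connected cosimple regular examples are the matroids $U_{1,m}$ and $M^*(K_m)$. The latter have girth $\nu$ and $\binom{\nu+1}2$ elements. We show that roughly this behaviour is forced in every proper minor-closed binary class.

**Theorem 6.** *A connected binary matroid is circuit-difference if and only if at least one of the following holds:*

*(i) it has no two disjoint circuits;*

*(ii) the complement of every circuit is a circuit;*

*(iii) it is a series extension of some $U_{1,m}$.*

*Moreover, for each proper minor-closed class of binary matroids there is a constant $c$ such that every nonempty, connected, cosimple circuit-difference member, other than the matroids $U_{1,m}$, satisfies*
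$$g\ge\nu-1\qquad\text{and}\qquad\frac{\nu^2}{c\log(2\nu)}\le n\le c\nu^2.$$

*Proof.* Sufficiency is immediate for (i), and follows from [5, Lemmas 2.2 and 2.3] for (ii) and (iii). Conversely, let $M$ be connected and circuit-difference. The following observation refines the proof of [5, Lemma 1.2].

> **(∗)** If a circuit $D$ meets two disjoint circuits $A$ and $B$, then $D\subseteq A\cup B$, and $(A\cup B)\setminus D$ is a circuit.

Indeed, the circuits $D\triangle A$ and $D\triangle B$ have symmetric difference $A\cup B$, so they are disjoint. Their intersection is $D\setminus(A\cup B)$, which proves the first assertion. Also, $D\triangle A$ meets $B$ and differs from it. So $(D\triangle A)\triangle B=(A\cup B)\setminus D$ is a circuit.

Suppose (i) fails, and let $Z$ be the union of two disjoint circuits. By (∗) and the connectivity of $M$, the matroid $M|Z$ is connected, and the complement in $Z$ of each of its circuits is a circuit. If $Z=E$, then (ii) holds.

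Otherwise, take a circuit $D$ meeting both $Z$ and $E\setminus Z$. By (∗), every circuit of $M|Z$ contains or avoids $D\cap Z$. So $D\cap Z$ lies in a single series class $P_1$ of $M|Z$.

Let $C$ be a circuit of $M|Z$ containing $P_1$. The same argument, applied to the circuit $D\triangle C$, shows that $C\setminus D$ lies in a single series class. Since $M|Z$ is connected and is not a circuit, each of its circuits contains at least two series classes. Hence $C$ consists of exactly two, and $D\cap Z=P_1$.

By connectivity, $P_1$ forms a circuit with every other series class of $M|Z$, and there are at least four classes in all. It also forms a circuit with $D\setminus Z$. Taking symmetric differences, we obtain disjoint nonempty sets $P_1,\dots,P_m$, with $m\ge5$, such that the union of any two is a circuit. Choose such a family with $m$ maximum, and let $P$ be its union.

Suppose a circuit $D'$ meets two of these sets, say $P_1$ and $P_2$. By (∗), it lies in $P_1\cup P_2\cup P_i\cup P_j$ for all distinct $i,j\ge3$. Since $m\ge5$, this forces $D'=P_1\cup P_2$.

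Suppose a circuit $D'$ meets exactly one of them, say $P_1$. Then $D'\not\subseteq P$. The circuit $D'\triangle(P_1\cup P_2)$ meets $P_2$ and is not contained in $P$, so it misses $P_1$ by the previous paragraph. Thus $P_1\subseteq D'$, and $D'\setminus P$ can be added to the family, a contradiction.

So every circuit meeting $P$ has the form $P_i\cup P_j$. Connectivity gives $P=E$, and (iii) holds.

For the last assertion, (i) or (ii) must hold. So the complement of a shortest circuit has nullity at most one, and $\nu\le g+1\le2g$. Theorem 3 gives $\nu^2=O(n\log(2\nu))$. Finally, the Growth Rate Theorem [14] says that a simple rank-$r$ member of a proper minor-closed class of binary matroids has $O(r^2)$ elements. Applying it to $M^*$ gives $n=O(\nu^2)$. ∎

## References

1. B. Bollobás and E. Szemerédi, Girth of sparse graphs, *J. Graph Theory* 39 (2002).
2. K. Chandrasekaran, C. Chekuri and W. Zhu, Random deletion for circuits in regular matroids, arXiv:2610.33918.
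3. Y. Cong, C. Xu and Y. Zhao, Derandomizing Karger's contraction algorithm for matroids, arXiv:2608.16298.
4. J. Davies, M. Hatzel, K. Knauer, R. McCarty and T. Ueckerdt, Girth in GF(q)-representable matroids, *Bull. London Math. Soc.* (2025); arXiv:2504.21797.
5. G. Drummond, T. Fife, K. Grace and J. Oxley, Circuit-difference matroids, arXiv preprint, January 2020.
6. J. Edmonds, Lehman's switching game and a theorem of Tutte and Nash-Williams, *J. Res. Nat. Bur. Standards* 69B (1965).
7. P. Erdős and L. Pósa, On the maximal number of disjoint circuits of a graph, *Publ. Math. Debrecen* 9 (1962).
8. S. Fenner, R. Gurjar and T. Thierauf, Bipartite perfect matching is in quasi-NC, *STOC* 2016.
9. J. Geelen, Small cocircuits in matroids, *European J. Combin.* 32 (2011).
10. J. Geelen, B. Gerards and G. Whittle, Disjoint cocircuits in matroids with large rank, *J. Combin. Theory Ser. B* 87 (2003).
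11. J. Geelen, B. Gerards and G. Whittle, The highly connected matroids in minor-closed classes, *Ann. Comb.* 19 (2015); arXiv:1312.5012.
12. J. Geelen and K. Kabell, The Erdős–Pósa property for matroid circuits, *J. Combin. Theory Ser. B* 99 (2009).
13. J. Geelen and R. Kapadia, Computing girth and cogirth in perturbed graphic matroids, *Combinatorica* 38 (2018).
14. J. Geelen, J. Kung and G. Whittle, Growth rates of minor-closed classes of matroids, *J. Combin. Theory Ser. B* 99 (2009).
15. J. Geelen and P. Nelson, Projective geometries in exponentially dense matroids. I, *J. Combin. Theory Ser. B* 113 (2015); arXiv:1209.1496.
16. R. Gurjar, T. Thierauf and N. Vishnoi, Isolating a vertex via lattices: polytopes with totally unimodular faces, arXiv:1708.02222.
17. R. Gurjar and N. Vishnoi, On the number of circuits in regular matroids (with connections to lattices and codes), arXiv:1807.05164.
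18. D. Haussler and E. Welzl, ε-nets and simplex range queries, *Discrete Comput. Geom.* 2 (1987).
19. S. Hoory, N. Linial and A. Wigderson, Expander graphs and their applications, *Bull. Amer. Math. Soc.* 43 (2006).
20. T. Kasami, S. Lin and W. Peterson, New generalizations of the Reed–Muller codes. I, *IEEE Trans. Inform. Theory* 14 (1968).
21. D. Karger, Global min-cuts in RNC, and other ramifications of a simple min-cut algorithm, *SODA* 1993.
22. D. Karger, Minimum cuts in near-linear time, *J. ACM* 47 (2000).
23. P. Nelson and S. van Zwam, On the existence of asymptotically good linear codes in minor-closed classes, *IEEE Trans. Inform. Theory* 61 (2015).
24. R. Streit, Asymptotically optimal bounds for counting near-minimum circuits in regular matroids, arXiv:2611.15755.
25. A. Subramanian, A polynomial bound on the number of light cycles in an undirected graph, *Inform. Process. Lett.* 53 (1995).
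26. S. Vadhan, Pseudorandomness, *Found. Trends Theor. Comput. Sci.* 7 (2012).
27. A. Vardy, The intractability of computing the minimum distance of a code, *IEEE Trans. Inform. Theory* 43 (1997).
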